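\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{es}{Exponential Sum Result}
\newtheorem{conc}{Concentration Result}
\newtheorem{pp}{Point Process Result}
\theoremstyle{remark}
\newtheorem*{xremark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tW}{\widetilde{W}}
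\DeclareMathOperator{\Av}{Av}

\begin{document}
\title[Minimum modulus with random multiplicative coefficients]{The minimum modulus of polynomials with random multiplicative coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Littlewood's minimum modulus problem for random multiplicative coefficients. If $f$ is a Steinhaus, Rademacher or extended Rademacher random multiplicative function, then for every $t>0$,
\[ \lim_{N\to\infty}\p\Bigl(\min_{|z|=1}\Bigl|\sum_{n\le N}f(n)z^n\Bigr|>\frac{t}{\sqrt N}\Bigr)=e^{-\lambda t}, \]
where $\lambda$ is $\sqrt{\pi/3}$, $\sqrt{\pi^3/72}$ or $\sqrt{\pi/12}$ respectively. The zeros at distance $O(N^{-2})$ from the unit circle converge to a Poisson process. We also determine the typical Mahler measure, and show that asymptotically half of the zeros lie in the unit disc.
\end{abstract}
\maketitle

\section{Introduction}
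\subsection{Background}
Littlewood~\cite{Lit} asked whether a polynomial $\sum_{n\le N}\pm z^n$ with independent random signs typically takes values of size $o(1)$ on the unit circle. Kashin~\cite{Kas} showed that it does. Konyagin~\cite{Kon} proved that the minimum modulus is typically at most $N^{-1/2+o(1)}$, and Konyagin and Schlag~\cite{KS} proved that it is rarely much smaller than $N^{-1/2}$. An exponential limit law at this scale was found by Yakir and Zeitouni~\cite{YZ} for Gaussian coefficients, and by Cook and Nguyen~\cite{CN} for independent, identically distributed sub-Gaussian coefficients. A related conjecture of Shepp and Vanderbei, that the zeros nearest to the circle obey a Poisson law, was proved by Michelen and Sahasrabudhe~\cite{MS} in the Gaussian case, and extended to other independent coefficients by Cook, Nguyen, Yakir and Zeitouni~\cite{CNYZ}.

We study these questions for
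\[ F_N(z)=\sum_{n\le N}f(n)z^n, \]
where $f$ is a multiplicative function whose values at the primes are independent. There are three standard models. A \emph{Steinhaus} function is completely multiplicative, with $f(p)$ uniform on the unit circle. A \emph{Rademacher} function is supported on the squarefree integers, with $f(p)$ uniform on $\{\pm1\}$. An \emph{extended Rademacher} function is completely multiplicative, again with $f(p)$ uniform on $\{\pm1\}$. We call the last two the real cases. Put $\sigma^2=6/\pi^2$ in the Rademacher case and $\sigma=1$ otherwise. Put $I=[0,1/2]$ in the real cases and $I=[0,1]$ in the Steinhaus case.

The typical and the large values of $F_N$ on the circle have been studied closely. Benatar, Nishry and Rodgers~\cite{BNR} proved a central limit theorem, and Hardy~\cite{Har} showed that the maximum is $\gg\sqrt{N\log N}$ with probability $1-o(1)$. Zhu and Zhang~\cite{ZZ} recently showed that in the Steinhaus case the maximum is almost surely asymptotic to $\sqrt{N\log N}$; they also report independent work of Koide. Much less is known about small values. The central limit theorem implies that the minimum is $o(\sqrt N)$, but we know of no earlier upper bound that saves a power of $N$, and of no lower bound of polynomial size. In particular, the multiplicative form of Littlewood's original question appears to have been open. Our main result gives the limit law in all three models.

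\begin{theorem}\label{T:min}
Let $f$ be a Steinhaus, Rademacher or extended Rademacher random multiplicative function. For every $t>0$,
\[ \lim_{N\to\infty}\p\Bigl(\min_{|z|=1}|F_N(z)|>\frac{t}{\sqrt N}\Bigr)=\exp\Bigl(-\frac{|I|}{\sigma}\sqrt{\frac{\pi}{3}}\;t\Bigr). \]
\end{theorem}

We deduce this from a description of the zeros. Write $\e(\theta)=e^{2\pi i\theta}$. To each simple zero $z=|z|\e(\theta)\ne0$ of $F_N$ with $\theta\in I\cap[0,1)$, attach the \emph{mark}
\[ (\theta,x,r)=\Bigl(\theta,\ N^2\log|z|,\ \frac{|zF_N'(z)|}{\sigma N^{3/2}}\Bigr)\in\Omega:=I\times\R\times(0,\infty), \]
and let $\Pi_N$ be the point process formed by these marks.

\begin{theorem}\label{T:zeros}
In each of the three models, $\Pi_N$ converges in distribution, for the vague topology, to the Poisson process on $\Omega$ with intensity
\[ d\nu=48r^3e^{-12r^2}\,d\theta\,dx\,dr. \]
Moreover, the probability that $F_N$ has no zero within distance $t/N^2$ of the unit circle tends to $\exp(-|I|t/3)$.
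\end{theorem}

Control of the small values also determines two global statistics.

\begin{theorem}\label{T:global}
In each of the three models we have, in probability,
\[ \frac{1}{\sigma\sqrt N}\exp\int_0^1\log|F_N(\e(\theta))|\,d\theta\longrightarrow e^{-\gamma/2},\qquad
\frac{\#\{|z|<1:F_N(z)=0\}}{N}\longrightarrow\frac12 . \]
Here $\gamma$ is Euler's constant, and zeros are counted with multiplicity.
\end{theorem}

For independent signs, the corresponding results are due to Choi and Erd\'elyi~\cite{CE} and Yakir~\cite{Yak}.

\begin{xremark}
In the Steinhaus case the rate in Theorem~\ref{T:min} is that of complex Gaussian coefficients; it appears as $2\sqrt{\pi/3}$ in~\cite{YZ}, where the degree is $2n$. In the real cases $|F_N(\e(\theta))|$ is even in $\theta$, and this halves the rate. The factor should be kept in mind when comparing with~\cite[Theorem~1.1]{CN}, where a single constant is displayed for real and complex coefficients.
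\end{xremark}

\subsection{Heuristic discussion}\label{s:heur}
For $\theta\in\T=\R/\Z$ and $s\in\C$, put
\[ P_\theta(s)=\frac{F_N(\e(\theta)e^{s/N})}{\sigma\sqrt N},\qquad U_\theta=P_\theta(0),\qquad W_\theta=P_\theta'(0). \]
Thus $U_\theta$ and $W_\theta$ are the normalised sums of $f(n)\e(n\theta)$ with weights $1$ and $n/N$. At a typical angle, $(U_\theta,W_\theta)$ should resemble the complex Gaussian vector with the same covariance, whose density on $\C^2$ is
\[ g(u,w)=\frac{12}{\pi^2}\exp\bigl(-|u|^2-12|w-u/2|^2\bigr). \]
When $U_\theta$ is very small, $P_\theta$ has a zero close to $S/N$, where $S=-NU_\theta/W_\theta$. Let $\theta$ run over the grid $\cX=N^{-2}\Z/\Z$. The zero has $x\approx\Re S$ and $r\approx|W_\theta|$, and $\theta$ is the grid point nearest to its argument when $|\Im S|<\pi$. The substitution $u=-Sw/N$ has Jacobian $|w|^2/N^2$. So each grid point should contribute a mark in $dx\,dr$ with probability
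\begin{equation}\label{e:intensity}
\frac{r^2}{N^2}\cdot2\pi\,dx\cdot2\pi r\,dr\cdot\frac{12}{\pi^2}e^{-12r^2}=\frac{48r^3e^{-12r^2}}{N^2}\,dx\,dr,
\end{equation}
which is the intensity in Theorem~\ref{T:zeros}.

To justify this we need the Gaussian approximation at scale $1/N$, jointly at several angles. It is false for some choices of angles, even at scale $1$. For example, $U_0\to0$ in probability in the Steinhaus and Rademacher cases, by a theorem of Harper~\cite{HarLM}. Also, in the Rademacher case $\sum_{j=0}^3U_{\theta+j/4}=0$ for every $\theta$. So we have to exclude relations between the angles, as well as individual angles that are close to rationals.

\subsection{Outline of the proof of the local limit theorem}\label{s:outline1}
We first fix notation. Let $0<\varepsilon\le10^{-4}$, and let $N$ be large. Implied constants and the small constants $c>0$ may depend on $\varepsilon$ and on any other parameter described as fixed. We write $\|\cdot\|$ for the distance to the nearest integer, and $\cP$ for the set of primes in $(N/2,N]$. Put
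\[ \M(Q)=\{\beta\in\T:\ \|q\beta\|\le Q/N\text{ for some }1\le q\le Q\},\qquad \M=\M(N^{1/100}). \]
The set $\M(Q)$ is a union of at most $Q^2$ arcs of total length at most $2Q^2/N$. Two angles $\theta,\theta'$ are \emph{linked} if $\theta-\theta'$ or $\theta+\theta'$ lies in $\M(N^\varepsilon)$. A tuple $\Theta=(\theta_1,\dots,\theta_k)$ is \emph{separated} if no entry lies in $\M$ and no two entries are linked.

Section~\ref{S:llt} proves a local limit theorem on average over separated tuples. The main task is to bound the characteristic function. A prime $p>\sqrt N$ enters $F_N$ linearly, so after conditioning on the smaller primes the characteristic function is a product. For $b\in\C$, the expectation $\E\,\e(\Re(f(p)b))$ equals $\cos(2\pi\Re b)$ in the real cases and the Bessel function $J_0(2\pi|b|)$ in the Steinhaus case. Hence, for an absolute constant $c_0>0$,
\begin{align}
|\E\,\e(\Re(f(p)b))|&\le\exp\bigl(-c_0\|2\Re b\|^2\bigr)&&\text{for all }b,\label{e:factor}\\
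|\E\,\e(\Re(f(p)b))|&\le\exp\bigl(-c_0\,\E(\Re(f(p)b))^2\bigr)&&\text{for }|b|\le1/4.\label{e:factor2}
\end{align}
At moderate frequencies we therefore need a lower bound for a conditional variance. We obtain it from the following estimate, as was done by Hardy~\cite{Har}, who built on the conditioning argument of Harper~\cite{HarLF}.

\begin{es}\label{es}
Suppose that $2\le Q\le N^{1/3}$ and $\beta\notin\M(Q)$. Then there is a reduced fraction $a/q$ with
\begin{equation}\label{e:dirichlet}
Q<q\le N/Q,\qquad|\beta-a/q|\le q^{-2}.
\end{equation}
If $h:[1,N]\to\C$ has supremum and total variation at most $1$, then
\[ \sum_{p\le N}h(p)\e(p\beta)\ll NQ^{-1/2}(\log N)^4. \]
\end{es}
\begin{proof}
The first statement is Dirichlet's theorem. The second follows by partial summation from Vinogradov's bound
$\sum_{n\le x}\Lambda(n)\e(n\beta)\ll(xq^{-1/2}+x^{4/5}+x^{1/2}q^{1/2})(\log x)^4$, for which see~\cite[Chapter~25]{Dav}.
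\end{proof}

At frequencies beyond $\sqrt N$ the variance gives no information. There we must show that a trigonometric sum with large coefficients cannot be close to an integer at almost every prime in $\cP$. Cook and Nguyen~\cite{CN} treat the analogous problem for a full interval of integers by taking finite differences. We also take differences, but choose a new popular difference at each step, as in Szemer\'edi's cube lemma. The resulting Lemma~\ref{l:lattice} applies to any set as dense as the primes, and needs only pairwise conditions on the angles.

\subsection{Outline of the proof of Theorems~\ref{T:min} and~\ref{T:zeros}}
We detect zeros by linearising on a grid and compute the factorial moments of their number. This is the scheme developed for independent coefficients in~\cite{KS,YZ,CN,CNYZ}. The local limit theorem evaluates the contribution of the separated tuples.

The remaining tuples are treated in Section~\ref{S:exc}. We show that $U_\theta$ is unlikely to be small anywhere on $\M$, and that the probability of finding two linked small values is $O(N^{-1/20})$. This saving does not depend on $\varepsilon$. By taking $\varepsilon$ small in terms of the order of the moment, we can therefore discard all non-separated tuples without studying their joint distribution. The other results that we quote are as follows.

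\begin{conc}[Esseen; see {\cite[Lemma~7.17]{TV}}]\label{conc}
For a random vector $X$ in $\R^d$ and any $r>0$,
\[ \sup_{y}\p(|X-y|\le r)\ll_d r^d\int_{|\xi|\le1/r}|\E\,\e(\xi\cdot X)|\,d\xi. \]
\end{conc}

\begin{pp}[Kallenberg {\cite[Theorem~4.7]{Kal}}]\label{pp}
Let $\Xi_N$ be point processes on $\Omega$. Suppose that $\E\,\Xi_N(B)\to\nu(B)$ and $\p(\Xi_N(B)=0)\to e^{-\nu(B)}$ for every finite union $B$ of relatively compact boxes. Then $\Xi_N$ converges in distribution to the Poisson process with intensity $\nu$.
\end{pp}

\section{Local Limit Theorem}\label{S:llt}
\subsection{Approximating by a Gaussian density}
In the real cases $(U_\theta,W_\theta)$ is discrete, so we add a very small noise. To each angle under consideration attach standard complex Gaussians $G_\theta,G'_\theta$, all independent of one another and of $f$, and put
\[ \tU_\theta=U_\theta+N^{-2}G_\theta,\qquad\tW_\theta=W_\theta+N^{-2}G_\theta'. \]
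Fix $k\ge1$. For a tuple $\Theta$ with distinct entries, let $g_\Theta$ be the density of $(\tU_{\theta_j},\tW_{\theta_j})_{j\le k}$ on $\C^{2k}$. We write $\Av$ for the average over $\Theta$, taken either over $\T^k$ or over $\cX^k$. Every statement involving $\Av$ holds for both choices.

\begin{proposition}\label{p:llt}
Every separated tuple satisfies $\|g_\Theta\|_\infty\ll(\log N)^{2k}$, and
\[ \Av\Bigl(\mathbf 1_{\Theta\ \mathrm{separated}}\,\|g_\Theta-g^{\otimes k}\|_\infty\Bigr)\longrightarrow0. \]
\end{proposition}

We deduce this from two lemmas. For $\xi=(\xi_j,\xi_j')_{j\le k}\in\C^{2k}$, write
\[ w_j(t)=\xi_j+\xi_j't,\qquad Z_\Theta=\Re\sum_{j\le k}(\xi_jU_{\theta_j}+\xi_j'W_{\theta_j}),\qquad\phi_\Theta(\xi)=\E\,\e(Z_\Theta). \]
The characteristic function of $g_\Theta$ is $\widetilde\phi_\Theta(\xi)=\phi_\Theta(\xi)\exp(-\pi^2|\xi|^2/N^4)$. That of $g^{\otimes k}$ is $\phi(\xi)=\E\,\e(Z)$, where $Z$ is a centred real Gaussian with variance $v=\frac12\sum_j\int_0^1|w_j(t)|^2dt$.

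\begin{lemma}\label{l:moments}
For fixed $\xi$ and $m$, we have $\Av|\E Z_\Theta^m-\E Z^m|^2\to0$ and $\Av|\phi_\Theta(\xi)-\phi(\xi)|\to0$. Also, for every fixed $C$,
\begin{equation}\label{e:sup}
\p\bigl(\max_\theta|U_\theta|>N^\varepsilon\bigr)\ll N^{-C}.
\end{equation}
\end{lemma}

\begin{lemma}\label{l:char}
There are numbers $L_\Theta\in\{1,\log N\}$ with $\Av\mathbf 1_{L_\Theta\ne1}\ll N^{-1/3}$ such that, for all separated $\Theta$ and all $\xi$,
\[ |\widetilde\phi_\Theta(\xi)|\le\exp\bigl(-c|\xi|^2/L_\Theta\bigr)+\exp\bigl(-N^{1/4}-|\xi|^2/N^4\bigr). \]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:llt}, assuming Lemmas~\ref{l:moments} and~\ref{l:char}]
The second term in Lemma~\ref{l:char} has integral $o(1)$. Fourier inversion therefore gives $\|g_\Theta\|_\infty\ll L_\Theta^{2k}$. This proves the first claim, and shows that the tuples with $L_\Theta\ne1$ contribute $o(1)$ to the average. For the others we use $\|g_\Theta-g^{\otimes k}\|_\infty\le\int|\widetilde\phi_\Theta-\phi|$. For fixed $R$, the range $|\xi|\le R$ contributes $o(1)$ on average, by Lemma~\ref{l:moments} and bounded convergence. The range $|\xi|>R$ contributes $O(e^{-cR^2})+o(1)$, by Lemma~\ref{l:char}. Now let $R\to\infty$.
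\end{proof}

\subsection{Moment estimates}
The count below adapts one of Benatar, Nishry and Rodgers~\cite{BNR}, which is based on a factorisation of Vaughan and Wooley.

\begin{proof}[Proof of Lemma~\ref{l:moments}]
Let each of $\mathbf v_1,\dots,\mathbf v_m$ be plus or minus a standard basis vector of $\Z^k$. Let $\mathcal N$ be the set of $(n_1,\dots,n_m)\in[1,N]^m$ whose product is a square. Call such a tuple \emph{paired} if the indices can be split into pairs $\{i,j\}$ with $n_i=n_j$ and $\mathbf v_i=-\mathbf v_j$. We claim that, uniformly in $\mathbf h\in\Z^k$,
\begin{equation}\label{e:count}
\begin{gathered}
|\mathcal N|\ll N^{m/2}(\log N)^{m^2},\\
\#\Bigl\{\mathbf n\in\mathcal N\text{ not paired}:\ \sum_in_i\mathbf v_i=\mathbf h\Bigr\}\ll N^{m/2-c}.
\end{gathered}
\end{equation}

Each prime divides an even number of the $n_i$ to an odd power. Pairing up those indices, prime by prime, we may write
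\[ n_i=x_{ii}^2\prod_{j\ne i}x_{ij},\qquad x_{ij}=x_{ji},\qquad\text{so that}\quad\prod_{i\le j}x_{ij}=(n_1\cdots n_m)^{1/2}. \]
Split into $O((\log N)^{m^2})$ dyadic boxes $X_{ij}\le x_{ij}<2X_{ij}$. Each relevant box has $\prod_{i\le j}X_{ij}\le N^{m/2}$ points, and the first bound follows.

Call $x_{ij}$ \emph{long} if $X_{ij}\ge N^{1/(2m+2)}$. If some $n_i$ involves no long variable, then $n_i\ll N^{1/2}$, and the box has $O(N^{m/2-1/4})$ points. Otherwise, fix the variables that are not long. Then $n_i=b_iM_i$, where $b_i$ is a positive integer and $M_i$ is a nonconstant monomial in the long variables. For $i\ne j$, the only variable that $M_i$ and $M_j$ can share is $x_{ij}$, so no monomial occurs more than twice. Consequently, if the polynomial $\sum_ib_iM_i\mathbf v_i-\mathbf h$ vanishes identically, then all the resulting tuples are paired. If it does not vanish identically, then by the Schwartz--Zippel lemma it vanishes for a proportion $O(N^{-1/(2m+2)})$ of the values of the long variables. This proves~\eqref{e:count}.

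Now expand $Z_\Theta^m$. The expectation of a product of factors $f(n_i)$ or $\overline{f(n_i)}$ has modulus at most $1$. It vanishes unless $\mathbf n\in\mathcal N$, because $f(p)$ and $-f(p)$ have the same law. Thus $\E Z_\Theta^m=\sum_{\mathbf h}a_{\mathbf h}\e(\mathbf h\cdot\Theta)$, with $|\mathbf h|\le mN$. Paired tuples have $\mathbf h=0$, so~\eqref{e:count} gives
\[ \sum_{\mathbf h\ne0}|a_{\mathbf h}|^2\le\max_{\mathbf h\ne0}|a_{\mathbf h}|\sum_{\mathbf h}|a_{\mathbf h}|\ll N^{-c}(\log N)^{m^2}. \]
Up to $o(1)$, only paired tuples contribute to $a_0$, and just $O(N^{m/2-1})$ of them are paired in more than one way. For a given pairing of the indices, each pair contributes the factor
\[ \frac1{2\sigma^2N}\sum_{j\le k}\sum_{n\le N}|f(n)|^2|w_j(n/N)|^2=v+o(1). \]
Hence $a_0\to\E Z^m$. The first assertion follows from Parseval's identity, which holds on $\cX^k$ as well because $mN<N^2/2$.

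For the second assertion, expand $\e(Z_\Theta)$ and $\e(Z)$ to order $2J-1$. This gives $\limsup\Av|\phi_\Theta(\xi)-\phi(\xi)|\le2(2\pi)^{2J}\E Z^{2J}/(2J)!$, which tends to $0$ as $J\to\infty$.

Finally, $U_\theta^m$ has at most $mN$ frequencies, so $\max_\theta|U_\theta|^{2m}\le mN\int_0^1|U_\theta|^{2m}d\theta$. The expectation of the right side is at most $N^{1+o(1)}$, by~\eqref{e:count}. Markov's inequality with $m$ large gives~\eqref{e:sup}.
\end{proof}

\subsection{Trigonometric sums are rarely close to integers}

\begin{lemma}\label{l:lattice}
Fix $K\ge1$. Suppose that $\alpha_1,\dots,\alpha_K$ and their differences $\alpha_i-\alpha_j$, $i\ne j$, all lie outside $\M(N^\varepsilon)$. Let
\[ \psi(n)=\sum_{j\le K}\Bigl(a_j+b_j\frac nN\Bigr)\e(n\alpha_j) \]
be real for all $n\in\Z$, and put $H(\psi)=\max_j(|a_j|+|b_j|)$. If $N^{-1/10}\le H(\psi)\le N^3$, then
\[ \#\bigl\{1\le n\le N:\ \|\psi(n)\|\le N^{-1/3}\bigr\}\le N/(\log N)^2. \]
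\end{lemma}
\begin{proof}
Put $\rho=N^{-\delta}$ and $\eta=\rho^{K+2}$, where $\delta>0$ is fixed so small that $\eta\ge N^{-\varepsilon}$ and $\eta^{4K}\ge N^{-1/10}$. Call a set of integers in $[1,N]$ \emph{dense} if it has at least $N/(\log N)^{O(1)}$ elements. Let $\beta$ range over the $\alpha_j$ and their differences.

\emph{Choosing a difference.} We claim that for every dense set $A$ there is an integer $d$ with
\begin{equation}\label{e:d}
\begin{gathered}
|d|\le\rho N,\qquad\|d\alpha_j\|\le\rho\ \text{ for all }j,\qquad\|d\beta\|\ge\eta\ \text{ for all }\beta,\\
|A\cap(A-d)|\ge|A|^2/(4N).
\end{gathered}
\end{equation}
By the pigeonhole principle there is a set $B$ of at least $(\rho/2)^{K+1}N$ integers in $[1,N]$, all of whose differences satisfy the first two conditions. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:cs}
\sum_{x,y\in B}|(A+x)\cap(A+y)|\ge\frac{|A|^2|B|^2}{2N}.
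\end{equation}
Approximate $\beta$ as in~\eqref{e:dirichlet}, with $Q=N^\varepsilon$. Among any $q$ consecutive integers $d$, at most $O(q\eta+1)=O(q\eta)$ satisfy $\|d\beta\|<\eta$. So there are $O(\eta N)$ such integers with $|d|\le N$. The pairs for which $x-y$ fails the third condition therefore contribute $O(\eta N|A||B|)$ to~\eqref{e:cs}. This is a proportion $O(\rho N/|A|)=o(1)$ of the right side, so one of the other pairs gives~\eqref{e:d}.

For such a $d$, and for $|\omega|=1$, replacing $\psi(n)$ by $\psi(n+d)-\omega\psi(n)$ acts on the coefficients by
\begin{equation}\label{e:step}
(a_j,b_j)\longmapsto\Bigl(\tau_ja_j+\e(d\alpha_j)\frac dNb_j,\ \tau_jb_j\Bigr),\qquad\tau_j=\e(d\alpha_j)-\omega.
\end{equation}
This multiplies $|a_j|+|b_j|$ by at most $|\tau_j|+\rho$. If $|\tau_j|\ge4\eta$, then inverting the map shows that it multiplies $|a_j|+|b_j|$ by at least $\eta^2$.

\emph{Shrinking the coefficients.} Suppose that the lemma fails, so that the set $A$ in its statement is dense. As long as $H(\psi)>1/(4K)$, choose $d$ as in~\eqref{e:d}, replace $\psi(n)$ by $\psi(n+d)-\psi(n)$, and replace $A$ by $A\cap(A-d)$. Here $4\eta\le|\tau_j|\le2\pi\rho$, so each step multiplies $H(\psi)$ by a factor between $\eta^2$ and $8\rho$. The process stops after $O(1)$ steps, with
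\[ N^{-1/10}\ll H(\psi)\le1/(4K). \]
The set $A$ is still dense, $\psi$ is still real, and $\|\psi(n)\|\ll N^{-1/3}$ on $A$. Since now $|\psi(n)|\le1/4$ on $[1,N]$, we obtain
\begin{equation}\label{e:small}
|\psi(n)|\ll N^{-1/3}\qquad(n\in A).
\end{equation}

\emph{Isolating one frequency.} Choose $j$ with $|a_j|+|b_j|=H(\psi)$. For each $i\ne j$ in turn, perform the following step twice: choose $d$ as in~\eqref{e:d}, replace $\psi(n)$ by $\psi(n+d)-\e(d\alpha_i)\psi(n)$, and replace $A$ by $A\cap(A-d)$. These steps preserve~\eqref{e:small} and keep $A$ dense. As $\tau_i=0$, the two steps remove the $i$th term, by~\eqref{e:step}. As $|\tau_j|\ge4\eta$, we end with
\[ \psi(n)=(a+bn/N)\e(n\alpha_j),\qquad|a|+|b|\gg\eta^{4K}N^{-1/10}\ge N^{-1/5}. \]
On the other hand,~\eqref{e:small} at the least and greatest elements of $A$ gives $|a|+|b|\le N^{-1/3+o(1)}$. This is a contradiction.
\end{proof}

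\subsection{Characteristic function estimates}

\begin{proof}[Proof of Lemma~\ref{l:char}]
For $|\xi|\ge N^3$ the Gaussian factor in $\widetilde\phi_\Theta$ suffices, so let $|\xi|\le N^3$. A prime $p\in\cP$ has no other multiple up to $N$. Conditioning on the values of $f$ at all other primes, and using~\eqref{e:factor}, we obtain
\[ |\phi_\Theta(\xi)|\le\exp\Bigl(-c_0\sum_{p\in\cP}\|\psi(p)\|^2\Bigr),\qquad\psi(n)=\frac{2}{\sigma\sqrt N}\,\Re\sum_{j\le k}w_j(n/N)\e(n\theta_j). \]
Since $\Theta$ is separated, the $2k$ frequencies $\pm\theta_j$ and their differences lie outside $\M(N^\varepsilon)$. If $|\xi|\le N^{0.45}$, then $\|\psi(p)\|=|\psi(p)|$. Exponential Sum Result~\ref{es} and the prime number theorem then give
\begin{align*}
\sum_{p\in\cP}\|\psi(p)\|^2&=\frac{2}{\sigma^2N}\sum_{j\le k}\sum_{p\in\cP}|w_j(p/N)|^2+O\bigl(|\xi|^2N^{-\varepsilon/2}(\log N)^4\bigr)\\
&\gg|\xi|^2/\log N.
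\end{align*}
If $|\xi|>N^{0.45}$, then Lemma~\ref{l:lattice} applies, since $H(\psi)\asymp|\xi|/\sqrt N$. It shows that $\|\psi(p)\|>N^{-1/3}$ for at least half of the primes in $\cP$, so the sum is $\gg N^{1/3}/\log N$. This proves the required bound with $L_\Theta=\log N$. For later use, we record that
\begin{equation}\label{e:primesum}
\sum_{p\in\cP}\|\psi(p)\|^2\gg\frac{\min(|\xi|^2,N^{1/3})}{\log N}\qquad(|\xi|\le N^3).
\end{equation}

It remains to remove the logarithm for most tuples when $|\xi|\le N^{0.45}$. Consider those linear forms $m\theta_i\pm m'\theta_j$, with $1\le m,m'\le N^{1/100}$ and $i,j\le k$, that are not identically zero. Put $L_\Theta=1$ if all of them take values outside $\M(N^{1/4})$, and $L_\Theta=\log N$ otherwise. Once the other variables are fixed, each form excludes, in a variable on which it depends, $O(N^{0.51})$ arcs of total length $O(N^{-1/2})$. There are $O(N^{1/50})$ forms, so $\Av\mathbf 1_{L_\Theta\ne1}\ll N^{-1/3}$.

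Suppose that $L_\Theta=1$, and condition on $(f(p))_{p\le N^{0.99}}$. Up to an additive constant, $Z_\Theta$ is then $\sum_{N^{0.99}<p\le N}\Re(f(p)b_p)$, where
\[ b_p=\frac1{\sigma\sqrt N}\sum_{m\le N/p}f(m)\sum_{j\le k}w_j(mp/N)\e(mp\theta_j)\ll|\xi|N^{-0.49}=o(1). \]
Expand $(2\Re b_p)^2$, and apply Exponential Sum Result~\ref{es} to each of the $O(N^{1/50})$ oscillating terms. Whatever the conditioned values are, we find
\begin{multline*}
\sum_p\|2\Re b_p\|^2=\frac2{\sigma^2N}\sum_{N^{0.99}<p\le N}\ \sum_{m\le N/p}|f(m)|^2\sum_{j\le k}|w_j(mp/N)|^2\\
+O\bigl(|\xi|^2N^{1/50-1/8}(\log N)^4\bigr).
\end{multline*}
The squarefree integers have a positive natural density, so the sum over $m$ is $\gg|\xi|^2N/p$ once $N/p$ exceeds an absolute constant. By Mertens' theorem the right side is $\gg|\xi|^2$. Now~\eqref{e:factor} gives $|\phi_\Theta(\xi)|\le e^{-c|\xi|^2}$.
\end{proof}

\section{Exceptional Angles}\label{S:exc}
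\subsection{Preliminary estimates}
Let $\cG$ be the event that $\max_\theta|U_\theta|\le N^\varepsilon$, and that $|G_\theta|,|G'_\theta|\le N^\varepsilon$ for all $\theta\in\cX$. By~\eqref{e:sup}, $\p(\cG^c)\ll N^{-C}$ for every fixed $C$. The maximum principle, applied inside and outside the unit circle, gives $|P_\theta(s)|\le e^{|s|}\max_{\theta'}|U_{\theta'}|$. By Cauchy's estimates, on $\cG$ we therefore have
\begin{equation}\label{e:deriv}
P_\theta'(s),\,P_\theta''(s)\ll N^\varepsilon\quad(|s|\le1),\qquad\frac{d}{d\theta}U_\theta=2\pi iNW_\theta\ll N^{1+\varepsilon}.
\end{equation}

Next, let $X=X_0+\sum_pf(p)\mathbf a_p$, where $X_0,\mathbf a_p\in\C^d$ are deterministic, $d\le2$ and $|\mathbf a_p|\ll N^{-1/2}$. Suppose that $\sum_p\E(\Re(f(p)\,\xi\cdot\mathbf a_p))^2\ge V|\xi|^2$ for all $\xi\in\C^d$. Then~\eqref{e:factor2} and Concentration Result~\ref{conc} give
\begin{equation}\label{e:coarse}
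\p(|X|\le r)\ll(r^2/V)^d\qquad(r\ge N^{-1/3}).
\end{equation}
The next lemma supplies values of $V$.

\begin{lemma}\label{l:spread}
For all $\beta\in\T$,
\[ |\cP|-\Bigl|\sum_{p\in\cP}\e(p\beta)\Bigr|\gg|\cP|\min(1,N\|2\beta\|)^2. \]
\end{lemma}
\begin{proof}
Put $Q=(\log N)^{12}$. If $\beta\notin\M(Q)$, the sum is $o(|\cP|)$ by Exponential Sum Result~\ref{es}. Otherwise $\beta=a/q+y/N$, with $(a,q)=1$, $q\le Q$ and $|y|\le Q$. The Siegel--Walfisz theorem then gives (see~\cite[Chapter~26]{Dav})
\[ \frac1{|\cP|}\sum_{p\in\cP}\e(p\beta)=\frac{2\mu(q)}{\varphi(q)}\int_{1/2}^1\e(yt)\,dt+o(1). \]
The main term has modulus at most $2/\pi$ if $q\ge3$ or $|y|\ge1$. In the remaining case $N\|2\beta\|=2|y|$. As the primes in $\cP$ are odd, we then have
\[ |\cP|^2-\Bigl|\sum_{p\in\cP}\e(p\beta)\Bigr|^2=\sum_{p,p'\in\cP}\Bigl(1-\cos\frac{2\pi(p-p')y}{N}\Bigr)\gg y^2|\cP|^2.\qedhere \]
\end{proof}

\subsection{The major arcs}

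\begin{proposition}\label{p:major}
With probability $1-o(1)$, we have $|U_\theta|\ge N^{-1/4}$ for all $\theta\in\M$.
\end{proposition}
\begin{proof}
The set $\{\theta\in\M:\|4\theta\|\ge N^{-1.02}\}$ has an $N^{-5/4}$-dense subset with $O(N^{0.27})$ points. If $\cG$ holds and the conclusion fails on this set, then by~\eqref{e:deriv} we have $|U_\theta|\le N^{-0.24}$ at one of these points. At each of them, Lemma~\ref{l:spread} gives
\[ \sum_{p\in\cP}\bigl(\Re(\xi\e(p\theta))\bigr)^2\ge\frac{|\xi|^2}2\Bigl(|\cP|-\Bigl|\sum_{p\in\cP}\e(2p\theta)\Bigr|\Bigr)\gg N^{-0.04}|\cP||\xi|^2. \]
In every model, $\E(\Re(f(p)b))^2\ge(\Re b)^2/2$. After conditioning on the primes outside $\cP$, we may therefore use~\eqref{e:coarse} with $V=N^{-0.05}$. The total probability is $\ll N^{0.27-0.48+0.05}=o(1)$.

If $\cG$ holds and the conclusion fails at some $\theta$ with $\|4\theta\|<N^{-1.02}$, then $|U_{j/4}|\le N^{-0.01}$ for some $0\le j\le3$. After the same conditioning, $\Re(\e(-j/4)U_{j/4})$ is a constant plus $(\sigma\sqrt N)^{-1}\sum_{p\in\cP}\pm\Re f(p)$. By~\eqref{e:factor2} and Concentration Result~\ref{conc} in dimension one, this event has probability $\ll N^{-0.01}\sqrt{\log N}$.
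\end{proof}

\subsection{Linked pairs}
If $U_\theta$ is of size $1/N$, we want to show that the value at a linked angle is unlikely to be small too. We use a thin set of primes to handle the fine scale at $\theta$, and the remaining large primes to handle a coarse scale at both angles.

\begin{proposition}\label{p:pairs}
Fix $A\ge1$. Suppose that $\theta,\theta'\in I\setminus\M$ are linked, and that $\|\theta-\theta'\|\ge N^{-1-2\varepsilon}$. Then
\[ \p\bigl(|U_\theta|\le A/N,\ |U_{\theta'}|\le N^{-1/10}\bigr)\ll N^{-2-1/6}. \]
\end{proposition}
\begin{proof}
Put $\beta=\theta'-\theta$. In the real cases $|U_{-\theta'}|=|U_{\theta'}|$, and $\|\theta+\theta'\|\ge1/N$ because $\theta,\theta'\in[0,1/2]\setminus\M$. In those cases, after replacing $\theta'$ by $-\theta'$ if necessary, we may assume that $\beta\in\M(N^\varepsilon)$. In all cases $\|\beta\|\ge N^{-1-2\varepsilon}$.

\emph{The conditional covariance.} Let $\cQ$ be the set of primes in $(N/3,N]$, and condition on $f$ at the primes outside $\cQ$. Let $|a|^2+|b|^2=1$. For $p\in\cQ$, the coefficient of $f(p)$ in $aU_\theta+bU_{\theta'}$ is
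\[ b_p=\frac1{\sigma\sqrt N}\sum_{m\le N/p}f(m)\e(mp\theta)\bigl(a+b\,\e(mp\beta)\bigr), \]
where only $m=1,2$ occur. We claim that
\begin{equation}\label{e:paircov}
\sum_{p\in\cQ}\E\bigl(\Re(f(p)b_p)\bigr)^2\gg N^{-4\varepsilon}/\log N.
\end{equation}

We first prove the same lower bound for $\sum|b_p|^2$. If $\|\beta-1/2\|\ge10^{-3}/N$, then $\|2\beta\|\ge N^{-1-2\varepsilon}$, and Lemma~\ref{l:spread} gives
\[ \sum_{p\in\cP}|a+b\,\e(p\beta)|^2\ge|\cP|-\Bigl|\sum_{p\in\cP}\e(p\beta)\Bigr|\gg N^{-4\varepsilon}|\cP|, \]
which suffices. Otherwise $|\e(mp\beta)-(-1)^m|<1/100$. If $|a-b|\ge1/10$, then $|b_p|\gg N^{-1/2}$ for all $p\in\cP$. If $|a-b|<1/10$, then $|a+b|\ge1$. For $p\in\cQ\setminus\cP$ the term $m=2$ then dominates, and again $|b_p|\gg N^{-1/2}$.

This proves~\eqref{e:paircov} in the Steinhaus case. In the real cases we have $2(\Re b_p)^2=|b_p|^2+\Re(b_p^2)$, so we must also bound $\sum b_p^2$. Its frequencies are $\ell\theta+\ell'\beta$, with $2\le\ell\le4$ and $0\le\ell'\le4$. If one of them lay in $\M(N^{1/200})$, then $\beta\in\M(N^\varepsilon)$ would imply $\theta\in\M(5N^{1/200+\varepsilon})\subseteq\M$, which is excluded. Exponential Sum Result~\ref{es} thus gives $\sum b_p^2\ll N^{-1/400}(\log N)^4$, and~\eqref{e:paircov} follows.

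\emph{A thin set of primes.} For $\xi\in\C$, put $T_p(\xi)=\|2\Re(\xi\e(p\theta))/(\sigma\sqrt N)\|^2$. Form $\cS\subseteq\cP$ by keeping each prime independently with probability $N^{-1/5}$. The mean over $\cS$ of
\[ J=\int_{|\xi|\le N}\exp\Bigl(-c_0\sum_{p\in\cS}T_p(\xi)\Bigr)d\xi \]
is at most $\int_{|\xi|\le N}\exp(-cN^{-1/5}\sum_{p\in\cP}T_p(\xi))\,d\xi$. By~\eqref{e:primesum} with $k=1$, this is $\ll N^{1/5}\log N$. By Markov's inequality we can fix a set $\cS$ with $|\cS|\le N^{4/5}$ and $J\ll N^{1/5}\log N$. Let $U^{\cS}_\theta=(\sigma\sqrt N)^{-1}\sum_{p\in\cS}f(p)\e(p\theta)$. Then~\eqref{e:factor} and Concentration Result~\ref{conc} give
\begin{equation}\label{e:fine}
\sup_y\p\bigl(|U_\theta^{\cS}-y|\le A/N\bigr)\ll N^{-2+1/5}\log N.
\end{equation}

\emph{Combining the two scales.} The vector $X=(U_\theta-U_\theta^{\cS},\,U_{\theta'}-U_{\theta'}^{\cS})$ is independent of $(f(p))_{p\in\cS}$. By Hoeffding's inequality, $|U^{\cS}_\theta|$ and $|U^{\cS}_{\theta'}|$ are at most $N^{-1/10}\log N$ outside an event of probability $O(N^{-3})$. Outside that event, the event in the proposition implies that $|X|\le4N^{-1/10}\log N$. Deleting $\cS$ changes the left side of~\eqref{e:paircov} by $O(N^{-1/5})$, so~\eqref{e:coarse} applies to $X$ with $d=2$ and $V=N^{-5\varepsilon}$. Conditioning on $X$ and using~\eqref{e:fine}, we bound the required probability by
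\[ \ll\bigl(N^{-1/5+5\varepsilon}(\log N)^2\bigr)^2N^{-2+1/5}\log N+N^{-3}\ll N^{-2-1/6}.\qedhere \]
\end{proof}

\section{Poisson Limit}
\subsection{Detecting zeros on the grid}
For $\theta\in\cX$, put $S_\theta=-N\tU_\theta/\tW_\theta$. A simple zero $s$ of $P_\theta$ corresponds to a zero of $F_N$ with coordinates
\[ \Bigl(\theta+\frac{\Im s}{2\pi N},\ N\Re s,\ |P_\theta'(s)|\Bigr). \]

\begin{lemma}\label{l:newton}
Fix $A\ge1$. Suppose that $\cG$ holds and that $\theta\in\cX$.
\begin{enumerate}[label=(\roman*)]
\item If $|S_\theta|\le A$ and $|\tW_\theta|\ge1/A$, then $P_\theta$ has a zero $s$ with
\begin{equation}\label{e:newton}
Ns=S_\theta+O(N^{\varepsilon-1}),\qquad P_\theta'(s)=\tW_\theta+O(N^{\varepsilon-1}).
\end{equation}
\item Every zero $s$ of $P_\theta$ with $|Ns|\le A$ and $|P'_\theta(s)|\ge1/A$ satisfies~\eqref{e:newton}, and $P_\theta$ has no other zero within distance $cN^{-\varepsilon}$ of it.
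\end{enumerate}
\end{lemma}
\begin{proof}
For $s\ll1/N$, Taylor's theorem and~\eqref{e:deriv} give
\begin{equation}\label{e:taylor}
P_\theta(s)=\tU_\theta+\tW_\theta s+O(N^{\varepsilon-2}),\qquad P'_\theta(s)=\tW_\theta+O(N^{\varepsilon-1}).
\end{equation}
Part (i) follows from Rouch\'e's theorem on a circle about $S_\theta/N$ whose radius is a large multiple of $N^{\varepsilon-2}$. The first claim in (ii) is immediate from~\eqref{e:taylor}. The second follows from $P_\theta(s')=P_\theta'(s)(s'-s)+O(N^\varepsilon|s'-s|^2)$.
\end{proof}

Let $\cD=(\cX\cap I)\setminus\M$, and let $\Xi_N$ be the process formed by the points
\[ (\theta,\Re S_\theta,|\tW_\theta|),\qquad\theta\in\cD,\quad|\Im S_\theta|\le\pi-N^{-1/2}. \]
Note that $\Xi_N$ does not depend on $\varepsilon$.

\subsection{Factorial moments}

\begin{proposition}\label{p:poisson}
Let $B$ be a fixed finite union of relatively compact boxes in $\Omega$, and put $Y=\Xi_N(B)$. For every fixed $k\ge1$,
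\[ \E\bigl[Y(Y-1)\cdots(Y-k+1)\bigr]\longrightarrow\nu(B)^k. \]
Moreover, $\Pi_N(B)=Y$ with probability $1-o(1)$.
\end{proposition}
\begin{proof}
Take $\varepsilon=10^{-4}/k$. Say that $\theta\in\cD$ is \emph{counted} if it contributes to $Y$. This is the event that $(\tU_\theta,\tW_\theta)$ lies in a certain set $R_\theta\subset\C^2$ of volume $O(N^{-2})$, on which $u\ll1/N$ and $w\ll1$. Only $o(N^2)$ grid points lie in $\M$, so the change of variables in~\eqref{e:intensity} gives
\[ \sum_{\theta\in\cD}\int_{R_\theta}g\longrightarrow\nu(B). \]
Let $Y_j$ be the number of separated ordered $j$-tuples of counted points. All but $o(N^{2j})$ tuples in $\cD^j$ are separated. Hence, for each fixed $j$, Proposition~\ref{p:llt} gives
\begin{equation}\label{e:sepmoment}
\E Y_j=\sum_{\substack{\Theta\in\cD^j\\ \text{separated}}}\int_{R_{\theta_1}\times\dots\times R_{\theta_j}}g_\Theta=\nu(B)^j+o(1).
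\end{equation}

On $\cG$, each counted point $\theta$ gives a zero of $F_N$, by Lemma~\ref{l:newton}(i). This zero has $|\Im(Ns)|<\pi$, so $\theta$ is the unique grid point nearest to its argument. Different counted points therefore give different zeros. By Lemma~\ref{l:newton}(ii), counted points are then at least $N^{-1-2\varepsilon}$ apart.

Let $\mathcal L$ be the event that $\cG$ fails or that two distinct counted points are linked. For each $\theta\in\cD$, the set of $\theta'$ allowed in Proposition~\ref{p:pairs} has an $N^{-11/10-2\varepsilon}$-dense subset with $O(N^{1/10+4\varepsilon})$ points. On $\cG$, a counted point has $U_\theta\ll1/N$. If it is linked to another counted point, then by~\eqref{e:deriv} we have $|U_{\theta'}|\le N^{-1/10}$ for some $\theta'$ in this subset. Proposition~\ref{p:pairs} now gives
\begin{equation}\label{e:linked}
\p(\mathcal L)\ll N^2\cdot N^{1/10+4\varepsilon}\cdot N^{-2-1/6}+\p(\cG^c)\ll N^{-1/20}.
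\end{equation}

The angles linked to a given one form $O(N^{2\varepsilon})$ arcs of total length $O(N^{2\varepsilon-1})$. On $\cG$, each counted point is therefore linked to at most $D\ll N^{4\varepsilon}$ counted points, including itself. If also $Y\ge4kD$, then choosing points one at a time shows that $Y_{2k}\ge(Y/2)^{2k}$. Since $Y\le N^2$ always, it follows from~\eqref{e:sepmoment} that
\[ \E Y^{2k}\ll D^{2k}+\E Y_{2k}+N^{4k}\p(\cG^c)\ll N^{8k\varepsilon}. \]
Outside $\mathcal L$ we have $Y(Y-1)\cdots(Y-k+1)=Y_k$. By the Cauchy--Schwarz inequality and~\eqref{e:linked}, the expectations of these two quantities differ by at most
\[ (\E Y^{2k})^{1/2}\,\p(\mathcal L)^{1/2}\ll N^{4k\varepsilon-1/40}=o(1). \]
This proves the first claim.

For the second claim, consider the $\theta\in\cD$ for which $(\theta,\Re S_\theta,|\tW_\theta|,\Im S_\theta)$ lies within $2N^{-1/2}$ of the boundary of $B\times[-\pi,\pi]$. By the density bound in Proposition~\ref{p:llt}, their expected number is $O(N^{-1/2}(\log N)^2)$. So we may assume that there are none, that $\cG$ holds, and that the conclusion of Proposition~\ref{p:major} holds. Then the zero attached to each counted point has its mark in $B$.

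Conversely, take a zero with mark in $B$, and let $\theta$ be a grid point nearest to its argument. Then $U_\theta\ll N^{\varepsilon-1}$ by~\eqref{e:deriv}, so $\theta\notin\M$. As $\M$ contains all angles within $1/N$ of the endpoints of $I$, we have $\theta\in\cD$. By Lemma~\ref{l:newton}(ii), $\theta$ is counted, and the given zero is the one attached to it. Hence $\Pi_N(B)=Y$.
\end{proof}

\subsection{Extreme derivatives are rare}
Vague convergence gives no information about marks with $r$ near $0$ or $\infty$. The following lemma deals with these.

\begin{lemma}\label{l:tight}
Fix $T\ge1$ and $A\ge2$. With probability at least $1-O_T(1/A)-o(1)$, we have
\[ 1/(2A)\le|P_\theta'(s)|\le2A \]
for all $\theta\in\T$ and all real $s$ such that $|s|\le T/N$ and $|P_\theta(s)|\le T/N$.
\end{lemma}
\begin{proof}
We may assume $\cG$ and the conclusion of Proposition~\ref{p:major}. By conjugation in the real cases, we may take $\theta\in I$. Re-centre at the nearest grid point, which lies in $\cD$ as in the last proof. Then $s$ becomes a complex number with $|s|\le(T+\pi)/N$. By~\eqref{e:taylor}, it suffices to show that the expected number of $\theta\in\cD$ with
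\[ |\tU_\theta|\le(T+4)(1+|\tW_\theta|)/N,\qquad|\tW_\theta|\notin[1/A,A] \]
is $O_T(1/A)$. By Proposition~\ref{p:llt}, the case $|\tW_\theta|<1/A$ contributes
\[ \ll_T A^{-2}N^{-2}\sum_{\theta\in\cD}\|g_\theta\|_\infty\ll A^{-2}. \]

Now let $R\ge A$. Fix a smooth function $h:\C\to[0,1]$ that equals $1$ on $1\le|w|\le2$ and is supported on $1/2\le|w|\le3$. The measure $E\mapsto\E[h(\tW_\theta/R)\mathbf 1_{\tU_\theta\in E}]$ on $\C$ has Fourier transform
\[ \E\bigl[h(\tW_\theta/R)\,\e(\Re(\xi\tU_\theta))\bigr]\ll\min\Bigl(R^{-6}\,\E|\tW_\theta|^6,\ \sup_{\xi'}|\widetilde\phi_\theta(\xi,\xi')|\Bigr). \]
The first bound is Markov's inequality, and the second follows from Fourier inversion for $h$. Take the geometric mean of the two bounds and integrate over $\xi$, using Lemma~\ref{l:char}. This shows that the measure has density $\ll R^{-3}L_\theta(\E|\tW_\theta|^6)^{1/2}$. The case $R\le|\tW_\theta|\le2R$ therefore contributes
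\[ \ll_T\frac{R^2}{N^2}\sum_{\theta\in\cD}R^{-3}L_\theta(\E|\tW_\theta|^6)^{1/2}\le\frac1R\bigl(\Av L_\theta^2\bigr)^{1/2}\bigl(\Av\E|\tW_\theta|^6\bigr)^{1/2}\ll\frac1R, \]
by Lemmas~\ref{l:moments} and~\ref{l:char}. Summing over $R=2^jA$ with $j\ge0$ completes the proof.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{T:zeros}]
By Proposition~\ref{p:poisson} and the method of moments, each $\Xi_N(B)$ converges in law to a Poisson variable with mean $\nu(B)$, and its mean converges too. Point Process Result~\ref{pp} gives the convergence of $\Xi_N$. With probability $1-o(1)$, the processes $\Pi_N$ and $\Xi_N$ give the same counts to any fixed finite collection of boxes. So $\Pi_N$ has the same limit.

By Lemma~\ref{l:tight}, outside an event of probability $O_t(1/A)+o(1)$, every zero within $t/N^2$ of the circle is simple and has $1/(2A)\le r\le2A$. Such a zero has $N^2\log|z|=N^2(|z|-1)+o(1)$. In the real cases, either it or its conjugate has argument in $I$. Letting $N\to\infty$ and then $A\to\infty$, the probability that there is no such zero tends to
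\[ \exp\Bigl(-2t|I|\int_0^\infty48r^3e^{-12r^2}dr\Bigr)=\exp(-|I|t/3).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:min}]
Put $m_N=N\min_\theta|U_\theta|$. Fix $0<\delta<t$ and $A\ge2$, and for $y>0$ let
\[ B_y=\{(\theta,x,r)\in\Omega:\ |x|r\le y,\ \ 1/(3A)\le r\le3A\}. \]
This is a compact set whose boundary has $\nu$-measure zero. Assume $\cG$ and the conclusion of Lemma~\ref{l:tight} with $T=t+1$.

Suppose that a zero has mark $(\theta,x,r)\in B_{t-\delta}$. Expanding $P_\theta$ about $x/N$ and using~\eqref{e:deriv} gives $N|U_\theta|=|x|r+o(1)$. Hence $m_N\le t$.

Conversely, suppose that $N|U_\theta|\le t$ for some $\theta$. Then $1/(2A)\le|W_\theta|\le2A$. As in Lemma~\ref{l:newton}(i), Rouch\'e's theorem gives a zero $s=-U_\theta/W_\theta+O(N^{\varepsilon-2})$ of $P_\theta$, with $P_\theta'(s)=W_\theta+o(1)$. The corresponding zero of $F_N$, or its conjugate in the real cases, has its mark in $B_{t+\delta}$.

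Theorem~\ref{T:zeros} therefore gives
\[ e^{-\nu(B_{t+\delta})}-O_t(1/A)-o(1)\le\p(m_N>t)\le e^{-\nu(B_{t-\delta})}+O_t(1/A)+o(1). \]
Let $N\to\infty$, then $A\to\infty$, and then $\delta\to0$. Since
\[ \nu\{|x|r\le t\}=96\,t|I|\int_0^\infty r^2e^{-12r^2}dr=|I|\sqrt{\pi/3}\;t, \]
we obtain $\p(m_N>t)\to\exp(-|I|\sqrt{\pi/3}\,t)$. The theorem follows, because $\sqrt N\min_{|z|=1}|F_N(z)|=\sigma m_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:global}]
Given $f$, let $\mu_N$ be the law of $(U_\theta,W_\theta)$ for uniform $\theta\in\T$. By Lemma~\ref{l:moments} with $k=1$ and $k=2$, the characteristic function of $\mu_N$ at each point converges in mean square to that of $g$. Hence $\mu_N$ converges weakly to $g$, in probability.

We claim that $\int_0^1|U_\theta|^{-3/2}d\theta$ is bounded in probability. By Proposition~\ref{p:major}, the set $\M$ contributes $O(N^{-0.98+3/8})$ with probability $1-o(1)$. For $\theta\notin\M$, Lemma~\ref{l:char} shows that $\tU_\theta$ has density $O(L_\theta)$. The event $|G_\theta|\le1$ is independent of $f$ and has a fixed positive probability, so
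\[ \E\,(|U_\theta|+N^{-2})^{-3/2}\ll\E|\tU_\theta|^{-3/2}\ll L_\theta. \]
Now $\int_0^1L_\theta\,d\theta\ll1$, and by Theorem~\ref{T:min} we have $\min_\theta|U_\theta|\ge N^{-2}$ with probability $1-o(1)$. The claim follows.

By Lemma~\ref{l:moments}, $\int_0^1(|U_\theta|^2+|W_\theta|^6)\,d\theta$ is bounded in probability. Hence so are $\int_0^1(\log|U_\theta|)^2d\theta$ and
\[ \int_0^1\Bigl|\frac{W_\theta}{U_\theta}\Bigr|^{6/5}d\theta\le\Bigl(\int_0^1|W_\theta|^6d\theta\Bigr)^{1/5}\Bigl(\int_0^1|U_\theta|^{-3/2}d\theta\Bigr)^{4/5}. \]
By truncation, the integrals of $\log|u|$ and $w/u$ against $\mu_N$ converge in probability to their integrals against $g$. Under $g$, the variable $|u|^2$ is exponential with mean one, and $w-u/2$ is centred and independent of $u$. So the two limits are $-\gamma/2$ and $1/2$. The first limit is the statement about the Mahler measure. For the second, when $F_N$ has no zero on the circle, the argument principle shows that it has exactly $N\int_0^1(W_\theta/U_\theta)\,d\theta$ zeros in the disc.
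\end{proof}

\end{document}
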